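\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[center]{titlesec}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tD}{\widetilde{\Delta}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bad}{Bad}

\title{\textbf{A Khintchine type theorem for arbitrary manifolds of matrices}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove the divergence half of the Khintchine--Groshev theorem on every affine subspace, and on every $C^{1,\alpha}$ submanifold, of the space of $n\times n$ matrices whose dimension exceeds $n(n-1)/2$. No curvature condition and no Diophantine condition is imposed, and the bound on the dimension is best possible. The approximating function satisfies a monotonicity condition of the kind originally used by Khintchine. The theorem extends to $m\times n$ matrices, with the best possible bound whenever $m$ divides $n$. The same argument gives a Hausdorff measure version, and a bound of the correct order for the codimension of the badly approximable matrices with a given constant.
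\end{abstract}

\section{Introduction}

A real $m\times n$ matrix $Y\in\Mat_{m,n}$ is a system of $m$ linear forms in $n$ variables. By Dirichlet's theorem, $\|Yq\|\ll |q|^{-n/m}$ for infinitely many $q\in\Z^n$, where $\|\cdot\|$ is the distance to $\Z^m$. For a nonincreasing function $\psi:[1,\infty)\to(0,\infty)$, put
$$W(\psi)=\{Y\in\Mat_{m,n}:\|Yq\|<\psi(|q|)\text{ for infinitely many }q\in\Z^n\}.$$
The theorem of Khintchine \cite{Kh} and Groshev \cite{Gr} says that $W(\psi)$ is null if the series
\begin{equation}\label{series}
\sum_{q=1}^\infty q^{n-1}\psi(q)^m
\end{equation}
converges, and has full measure if it diverges. We use Euclidean norms throughout. The corresponding results for the sup norm follow at once.

One would like to know which submanifolds inherit this theorem. The convergence half fails on proper rational subspaces, so it needs a hypothesis of curvature or of Diophantine type. These subspaces do not obstruct the divergence half, since on them approximation is only easier.

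For vectors, that is, when $\min(m,n)=1$, much is known. Both halves hold on nondegenerate manifolds: see \cite{BBKM} for dual approximation, \cite{BDV07,Be,BY,BD} for simultaneous approximation, and \cite{BDY} for weights. Ram\'irez, Simmons and S\"uess \cite{RSS} proved the divergence half on affine coordinate subspaces of dimension at least two, as evidence for the conjecture that it holds on all affine subspaces. Alvey \cite{Al}, building on \cite{HL}, proved it under a multiplicative Diophantine condition on the subspace. Huang \cite{Hu} weakened this to a bound on the ordinary exponent. The dual problem on affine subspaces is treated in \cite{BGGV}.

For $m,n\ge2$ the theory is far less developed. There are criteria for extremality \cite{KMW,BKM,ABRS} and for the non-improvability of Dirichlet's theorem \cite{SY,Ya}, and a Khintchine--Groshev theory is asked for in \cite{BKM}. Here the divergence half meets a real obstruction. Let $g=\gcd(m,n)$, and fix a badly approximable matrix $Z$ of size $(m/g)\times(n/g)$; see \cite{Sc}. The block upper triangular matrices with $g$ diagonal blocks equal to $Z$ form an affine subspace $\mathcal L_0$ of dimension
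\begin{equation}\label{example}
\frac{mn}{2}\Bigl(1-\frac1g\Bigr).
\end{equation}
By looking at the last nonzero block of $q$, we find $c>0$ such that $\|Yq\|\ge c|q|^{-n/m}$ for all $Y\in\mathcal L_0$ and all $q\ne0$. Thus $\mathcal L_0$ misses $W(cq^{-n/m})$, although \eqref{series} diverges.

We show that for square matrices, and more generally when $m$ divides $n$, nothing of larger dimension can fail. Define
$$D(m,n)=\begin{cases}\frac12(mn-m-n+g)&\text{if }m\le n,\\[2pt] \frac12(n-1)(2m-n)&\text{if }m>n,\end{cases}
\qquad\qquad
\gamma_0=\max_{1\le r\le m}\frac{\lceil nr/m\rceil-1}{r},$$
so that $0\le\gamma_0<n/m$. Call $\psi$ \emph{regular} if $q^\gamma\psi(q)$ is nonincreasing for some $\gamma>\gamma_0$. This is weaker than asking that $q^n\psi(q)^m$ be nonincreasing, which for $n=1$ is the hypothesis of \cite{Kh}. Throughout, $0<\alpha\le1$.

\begin{theorem}\label{main}
Let $\M\subseteq\Mat_{m,n}$ be a $C^{1,\alpha}$ submanifold of dimension $d>D(m,n)$, for instance an affine subspace. If $\psi$ is regular and \eqref{series} diverges, then almost every point of $\M$ lies in $W(\psi)$.
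\end{theorem}

If $m$ divides $n$, or if $n=1$, then $D(m,n)$ equals \eqref{example}, so the bound on $d$ cannot be lowered. In particular the exact threshold for $n\times n$ matrices is $n(n-1)/2$. The manifold may be flat, it may lie in a Schubert variety, and its coefficients may be Liouville numbers.

Two questions are left open. For the remaining pairs $(m,n)$ we only locate the threshold between \eqref{example} and $D(m,n)$. Also, the proof uses the regularity of $\psi$, and we do not know whether Theorem \ref{main} holds for every nonincreasing $\psi$.

Theorem \ref{main} has a counterpart of Jarn\'ik type.

\begin{theorem}\label{jarnik}
Let $\M$ be as in Theorem \ref{main}, and let $\psi$ be regular with exponent $\gamma$. There is $\sigma_0>0$, depending only on $m,n,\alpha,\gamma$, such that for $d-\sigma_0\le s<d$,
$$\mathcal H^s(W(\psi)\cap\M)=\infty\quad\text{if}\quad\sum_{q=1}^\infty q^{n-1}\psi(q)^m\Bigl(\frac{\psi(q)}q\Bigr)^{s-d}=\infty .$$
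\end{theorem}

For $n=1$ this is the series in \cite[Theorem 2]{Al}. Write $W(\tau)$ for $W(q^{-\tau})$. Taking $\gamma=n/m$ gives the following.

\begin{corollary}
For $\M$ as in Theorem \ref{main} and all $\tau\ge n/m$ sufficiently close to $n/m$,
$$\dim (W(\tau)\cap\M)\ge d-\frac{m\tau-n}{\tau+1}.$$
\end{corollary}

Equality holds when $\M=\Mat_{m,n}$, by \cite{BoD}. Our last result concerns the set $\Bad(c)$ of matrices with $\|Yq\|\ge c|q|^{-n/m}$ for all $q\neq0$.

\begin{theorem}\label{drop}
Let $\mathcal L\subseteq\Mat_{m,n}$ be an affine subspace of dimension $d>D(m,n)$. There is $\kappa>0$, depending only on the direction of $\mathcal L$, such that
$$\dim(\Bad(c)\cap\mathcal L)\le d-\kappa c^m\qquad(0<c<1).$$
\end{theorem}

The order $c^m$ is the true one for $\mathcal L=\Mat_{m,n}$, by a theorem of Simmons \cite{Si}.

As in \cite{RSS,BLVV,Al}, we find approximations by stretching a convex body along some directions of the manifold. Section \ref{directions} shows that above the threshold these directions can be chosen once and for all, whatever the arithmetic of $\M$. The usual next step is ubiquity \cite{BDV06}, which in \cite{Al} is verified through an upper bound for the number of rational points near the subspace. No such bound holds here. Instead, Sections \ref{counting} and \ref{replace} bound each dyadic block of \eqref{series} by an integral of Marcinkiewicz type (see \cite[Chapter I]{St}), formed from the distance to the non-approximable set. These integrals can be summed directly.

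We write $N=m+n$. Matrices carry the Hilbert--Schmidt norm.

\section{Choice of directions}\label{directions}

\begin{definition}
A linear subspace $U\subseteq\Mat_{m,n}$ is \emph{spanning}, with constant $a>0$, if there is a subspace $T\subseteq\R^m$ of dimension $r\ge1$ with the following two properties. The image of every $Z\in U$ lies in $T$. Every subspace of $\R^n$ of dimension $k=\lceil nr/m\rceil$ contains a unit vector $q$ such that
\begin{equation}\label{span}
\{Zq:Z\in U,\ |Z|\le1\}\supseteq\{p\in T:|p|\le a\}.
\end{equation}
\end{definition}

\begin{proposition}\label{linalg}
Every linear subspace of $\Mat_{m,n}$ of dimension greater than $D(m,n)$ contains a spanning subspace.
\end{proposition}

This is the only use of the bound on the dimension. Our theorems therefore also hold for any manifold whose tangent spaces contain spanning subspaces. An example is any translate of the space of Hankel matrices, which has dimension $m+n-1$.

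For a subspace $V\subseteq\Hom(E,F)$ and a subspace $T\subseteq F$, let $V(T)$ consist of the elements of $V$ with image in $T$. Call $T$ a \emph{block} of $V$ if $V(T)q=T$ for some $q\in E$. This equality then holds for a Zariski open set of $q$. Hence a sum of blocks is a block, and there is a largest block. The next lemma is a form of Atkinson's bound \cite{At,SP}, and its proof is the argument of Flanders \cite{Fl}.

\begin{lemma}\label{flanders}
Let $\dim E=k\ge1$ and $\dim F=j$. If $V\subseteq\Hom(E,F)$ has no nonzero block, then
$$\dim V\le\sum_{i=0}^{j-1}\min(i,k-1).$$
\end{lemma}

\begin{proof}
We may assume $V\ne0$. This forces $k\ge2$, since for $k=1$ the space $VE$ is a block. We use induction on $k$. Choose $q$ so that $F_1=Vq$ has maximal dimension $j_1$. Then $j_1<j$, because $F$ is not a block. Let $V_1=\{Z\in V:Zq=0\}$.

Every $Z\in V_1$ has image in $F_1$. Indeed, suppose that $Zq'\notin F_1$, and choose $Z_i\in V$ so that $Z_1q,\dots,Z_{j_1}q$ is a basis of $F_1$. For small $\varepsilon\neq0$, the images of $q+\varepsilon q'$ under $Z,Z_1,\dots,Z_{j_1}$ are independent. This contradicts the choice of $q$.

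So $V_1\subseteq\Hom(E/\R q,F_1)$, and $V_1$ has no nonzero block. By induction,
\[\dim V\le j_1+\sum_{i=0}^{j_1-1}\min(i,k-2)=\sum_{i=1}^{j_1}\min(i,k-1).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{linalg}]
Put $c_i=\lceil ni/m\rceil$ if $m\le n$, and $c_i=\max(1,i-m+n)$ if $m>n$. In both cases $c_1+\dots+c_m=mn-D(m,n)$, and
\begin{equation}\label{ci}
c_{r-i}\le\max(1,\lceil nr/m\rceil-i)\qquad(0\le i<r\le m).
\end{equation}
Let $U_0$ be the given subspace. Choose $T\subseteq\R^m$ of least dimension $r$ such that $U=U_0(T)$ has codimension less than $c_1+\dots+c_r$ in $\Hom(\R^n,T)$. The space $\R^m$ qualifies and the zero space does not, so $r\ge1$.

Let $E\subseteq\R^n$ have dimension $k=\lceil nr/m\rceil$. Let $V\subseteq\Hom(E,T)$ be the restriction of $U$ to $E$, and let $T'$ be the largest block of $V$. Suppose that $j=\dim T/T'$ is positive. The image of $V$ in $\Hom(E,T/T')$ has no nonzero block, since the preimage of such a block would be a block of $V$. By Lemma \ref{flanders} and \eqref{ci}, the codimension of this image is at least
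$$\sum_{i=0}^{j-1}\max(1,k-i)\ge c_{r-j+1}+\dots+c_r .$$
The image of $U$ in $\Hom(\R^n,T/T')$ has at least the same codimension, and the kernel of this projection of $U$ is $U_0(T')$. Therefore $U_0(T')$ has codimension less than $c_1+\dots+c_{r-j}$ in $\Hom(\R^n,T')$. This contradicts the choice of $T$.

Hence every such $E$ contains a vector $q$ with $Uq=T$. Compactness of the Grassmannian gives a uniform constant in \eqref{span}.
\end{proof}

\section{Counting problem}\label{counting}

Fix $\gamma>\gamma_0$ and put
$$\eta=\frac{\gamma-\gamma_0}{1+\gamma},\qquad\lambda=\frac{2(1+\gamma)}\gamma+\frac1\eta,\qquad\theta=\frac1\lambda .$$
Let $U$ be a spanning subspace, with $a,T,r,k$ as in the definition. Since $k-1\le\gamma_0r$,
\begin{equation}\label{exponents}
k-1\le\gamma r,\qquad\frac{r+k-1}{1+\gamma}\le r-\eta .
\end{equation}
Write the vectors of $\R^N$ as $v=(p,q)$ with $p\in\R^m$ and $q\in\R^n$, and set $u_Y(p,q)=(p+Yq,q)$. Let $p_T$ be the orthogonal projection of $p$ on $T$. For $x,h\ge1$ we use the Euclidean norms
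$$|v|_x^2=x^{-2\gamma}|p|^2+x^2|q|^2,\qquad [v]_h^2=h^{-2}|p_T|^2+|p-p_T|^2+|q|^2 .$$
The first measures approximation with denominators smaller by a factor $x$. The unit ball of the second is stretched along $T$. For a discrete subgroup $\Gamma$, the symbols $|\Gamma|$, $|\Gamma|_x$ and $[\Gamma]_h$ denote its covolume in its span with respect to the corresponding norm. The zero subgroup has covolume $1$. We have
\begin{equation}\label{norms}
[\Gamma]_h\ge h^{-r}|\Gamma|,\qquad\text{and}\qquad |v|_x\le x[v]_h\ \text{ when }h=x^{1+\gamma}.
\end{equation}

The following proposition is the core of the paper. It says that a set of parameters with no short lattice vector has many gaps close to it.

\begin{proposition}\label{core}
There is $K\ge1$, depending only on $m,n,\gamma,a$, with the following property. Let $\Lambda\subset\R^N$ be a lattice of covolume $1/\beta$, where $0<\beta\le1$. Let $B\subset U$ be a ball of radius $R=K\beta^{-\lambda}$. Let $X\subseteq U$ be a closed set which meets $B$ and satisfies
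$$|u_Yv|_x\ge K\qquad(Y\in X,\ v\in\Lambda\setminus\{0\},\ 1\le x\le R).$$
Then, with an implied constant depending only on $m,n,\gamma,a$,
$$\int_{2B\setminus X}(1+\dist(Y,X))^{-\theta}\,dY\gg\beta\vol(B).$$
\end{proposition}

We use three groups of standard facts. In all of them the dimensions are bounded in terms of $N$.

\begin{enumerate}
\item[(F1)] \emph{Lattices} \cite{Ca}. Consider a Euclidean lattice of rank $l$ and covolume $\Delta$. The unit ball contains $\gg1/\Delta$ of its points, counting $0$. In particular $\Delta\gg1$ if all nonzero vectors have length at least $1$. If the covering radius is at most $C$, then every ball of radius $\rho\ge2C$ in the span contains $\asymp\rho^l/\Delta$ points. The product of the covering radius and the length of a shortest nonzero dual vector is $\ll1$.

\item[(F2)] \emph{Polynomials} (the inequalities of Markov and Remez). Let $w$ be a polynomial map of degree at most $N$, and let $M$ be the supremum of $|w|$ on a ball $B$ of radius $R$. Then $|\nabla w|\ll M/R$ on $2B$. The proportion of $B$ on which $|w|<\varepsilon M$ is $\ll\varepsilon^{c}$, for some $c>0$.

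\item[(F3)] \emph{Quantitative nondivergence} (\cite[Theorem 5.2]{KM}; see also \cite{Kl}). Let $B$ be a ball and let $\phi:3^lB\to\mathrm{GL}_l(\R)$ be continuous. Suppose that for every nonzero primitive subgroup of $\Z^l$, the covolume of its image under $\phi(Y)$ has supremum at least $1/C$ on $B$, and on $3^lB$ is within a factor $C$ of the norm of a polynomial map of degree at most $N$. Then the proportion of $Y\in B$ for which $\phi(Y)\Z^l$ has a nonzero vector shorter than $\varepsilon$ tends to $0$ with $\varepsilon$, at a rate depending only on $C$ and $N$.
\end{enumerate}

We begin the proof of Proposition \ref{core} with two reductions. If $X$ fills less than half of $B$, then the integral is at least $\frac12(1+2R)^{-\theta}\vol(B)$, which suffices because $\lambda\theta=1$. So assume that $\vol(X\cap B)\ge\frac12\vol(B)$. For the rest of this section, implied constants depend on $m,n,\gamma,a$ but \emph{not on $K$}, which is taken large in terms of them.

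For a subgroup $\Gamma\subseteq\Lambda$ put
$$\Delta_x(\Gamma)=\sup_{Y\in B}|u_Y\Gamma|_x,\qquad\tD_h(\Gamma)=\sup_{Y\in B}[u_Y\Gamma]_h .$$
Since $X$ meets $B$, (F1) gives $\Delta_x(\Gamma)\gg1$ for $1\le x\le R$. Call $\Gamma$ \emph{large} if its rank is at least $r+k$, and \emph{small} otherwise. Thus $\Lambda$ is large and $0$ is small.

We pass to an extremal sublattice, in the spirit of the filtrations used in \cite{BS}. Choose $x_0\in[1,R]$ and a large $\Gamma$ for which $x_0^{\gamma/2}\Delta_{x_0}(\Gamma)$ is at most twice its infimum over all such choices. Put $b=1/\Delta_{x_0}(\Gamma)$. Comparison with the pair $(1,\Lambda)$ gives
\begin{equation}\label{b}
\beta x_0^{\gamma/2}\le 2b\ll1 .
\end{equation}
The map $(p,q)\mapsto(x_0^{-\gamma}p,x_0q)$ conjugates $u_Y$ to $u_{Y/\omega}$, where $\omega=x_0^{1+\gamma}$. Apply this map to $\Lambda$, divide $B$ and $X$ by $\omega$, and keep the same letters. By \eqref{b}, the new ball has radius
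$$R_1=R/\omega\gg K\beta^{-1/\eta}\gg Kb^{-1/\eta}\gg K.$$
The hypothesis on $X$ still holds for $1\le x\le R_1$, and now
\begin{equation}\label{minimal}
\Delta_1(\Gamma)=\frac1b,\qquad x^{\gamma/2}\Delta_x(\Gamma')\ge\frac1{2b}\quad\text{for all large $\Gamma'$ and }1\le x\le R_1 .
\end{equation}
In these coordinates we shall prove
\begin{equation}\label{goal}
\int_{2B\setminus X}(1+\dist(Y,X))^{-\eta}\,dY\gg b\vol(B).
\end{equation}
This implies the proposition. Indeed $\theta\le\eta$ and $\omega^\theta\le x_0^{\gamma/2}$, so $(1+z/\omega)^{-\eta}\le x_0^{\gamma/2}(1+z)^{-\theta}$ for $z\ge0$. The factor $x_0^{\gamma/2}$ is absorbed by \eqref{b}.

Let $P_Y$ be the span of $u_Y\Gamma$. The first lemma shows that $P_Y$ usually contains a vector which $U$ can move in every direction of $T$.

\begin{lemma}\label{shape}
There is a set $G_0\subseteq B$ with $\vol(G_0)\ge\frac45\vol(B)$ such that for every $Y\in G_0$:
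\begin{enumerate}
\item[(a)] $P_Y$ contains a vector $v_Y=(p_Y,q_Y)$ with $|v_Y|\ll1$, where $q_Y$ is a unit vector satisfying \eqref{span};
\item[(b)] $[u_Y\Gamma]_h\asymp\tD_h(\Gamma)\asymp1/(bh^r)$ for $1\le h\le R_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi(Y)$ be the $k$-th largest singular value of the projection $P_Y\to\R^n$. Let $x$ be a large constant, and suppose that $\xi(Y)\le x^{-1-\gamma}$. Take an orthonormal basis of $P_Y$ made of singular vectors. The first $k-1$ of them have $|\cdot|_x$ at most $x$. The others, of which there are at least $r+1$, have $|\cdot|_x$ at most $2x^{-\gamma}$. By Hadamard's inequality and \eqref{exponents},
$$|u_Y\Gamma|_x\ll x^{k-1-\gamma(r+1)}|u_Y\Gamma|\le x^{-\gamma}/b .$$
If this held on a tenth of $B$, then (F2) would give $\Delta_x(\Gamma)\ll x^{-\gamma}/b$. For large $x$ that contradicts \eqref{minimal}. So $\xi(Y)\gg1$ on nine tenths of $B$. By (F2), also $|u_Y\Gamma|\gg1/b$ on nine tenths of $B$. Let $G_0$ be the set where both bounds hold.

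For $Y\in G_0$, the projection of the unit ball of $P_Y$ contains a $k$-dimensional ball about $0$ of radius $\gg1$. Since $U$ is spanning, (a) follows.

Let $w(Y)$ be the image under $u_Y$ of the exterior product of a basis of $\Gamma$, and let $Z\in U$. Differentiating the identity $u_{tZ}v_Y\wedge w(Y+tZ)=0$ at $t=0$ gives
$$(Zq_Y,0)\wedge w(Y)=-v_Y\wedge\partial_Zw(Y).$$
Here $|w(Y)|\gg1/b$, while $|\partial_Zw(Y)|\ll|Z|/(bR_1)$ by (F2). So $(Zq_Y,0)$ is within $O(|Z|/R_1)$ of $P_Y$. By \eqref{span}, every unit vector of $T\times\{0\}$ is within $O(1/R_1)$ of $P_Y$.

Hence $P_Y$ has an $r$-dimensional subspace on which $[v]_h\ll|v|/h$ for $h\le R_1$. Hadamard's inequality gives $[u_Y\Gamma]_h\ll1/(bh^r)$, and \eqref{norms} gives the reverse bound. As this holds on all of $G_0$, the estimate for $\tD_h(\Gamma)$ follows from (F2).
\end{proof}

Next we stretch along $T$ just far enough for the lattice to fill the stretched ball. At that scale a small subgroup still accounts for a positive proportion of the points.

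\begin{lemma}\label{critical}
There are a power of two $H$ with $1\le H\ll R_1/K$, a small subgroup $\Gamma_0\subseteq\Gamma$, and a set $G\subseteq G_0\cap X$ with $\vol(G)\ge\frac15\vol(B)$, such that:
\begin{enumerate}
\item[(a)] $\tD_H(\Gamma_0)\ll1/(bH^r)$;
\item[(b)] for $Y\in G$, the covering radius of $u_Y\Gamma$ in $(P_Y,[\cdot]_H)$ is $\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma'$ be small and let $h=x^{1+\gamma}\le R_1$. By \eqref{norms} and \eqref{exponents},
$$\tD_h(\Gamma')\ge x^{-(r+k-1)}\Delta_x(\Gamma')\gg h^{\eta-r}.$$
So there is a least power of two $H\ge1$ such that $\tD_H(\Gamma')\ge1/(bH^r)$ for all small $\Gamma'\subseteq\Gamma$, and it satisfies $H\ll b^{-1/\eta}\ll R_1/K$. If $H>1$, let $\Gamma_0$ be a small subgroup violating the condition at $H/2$. Then (a) holds because $\tD_h$ decreases with $h$. If $H=1$, take $\Gamma_0=0$ and use $b\ll1$.

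For large $\Gamma'$, \eqref{norms} and \eqref{minimal} give $\tD_H(\Gamma')\ge1/(2bH^r)$. This bound therefore holds for every subgroup of $\Gamma$.

By Lemma \ref{shape}(b) and (F2), we can cover $G_0$ by $O(1)$ balls $B'$ of radius $\asymp R_1$ such that $3^NB'\subseteq2B$ and $[u_Y\Gamma]_H\asymp1/(bH^r)$ on $3^NB'$. Consider the lattice dual to $u_Y\Gamma$ in $(P_Y,[\cdot]_H)$. Its primitive subgroups are the annihilators of the groups $u_Y\Gamma'$ with $\Gamma'$ primitive in $\Gamma$. On $3^NB'$ their covolumes are
$$[u_Y\Gamma']_H/[u_Y\Gamma]_H\asymp bH^r[u_Y\Gamma']_H .$$
The right side is the norm of a polynomial map. Its supremum is $\gg1$ on $B$, and hence on $B'$ by (F2). By (F3), the dual lattice has no nonzero vector shorter than a fixed constant, except for $Y$ in a subset of $G_0$ of measure at most $\frac1{10}\vol(B)$. Remove this subset from $G_0\cap X$ to obtain $G$. Then (b) follows from (F1).
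\end{proof}

\begin{proof}[End of the proof of Proposition \ref{core}]
Fix $Y_0\in G$, and let $C_1$ bound the covering radius in Lemma \ref{critical}(b). Put $C_2=(2C_1+1)/a$. Let $\mathcal V$ be the set of points of $u_{Y_0}\Gamma$ within $[\cdot]_H$-distance $2C_1$ of $C_2v_{Y_0}$. By (F1) and Lemma \ref{shape}(b),
$$\#\mathcal V\gg bH^r .$$
Every $v=(p,q)\in\mathcal V$ has $[v]_H\ll1$. Since $|q-C_2q_{Y_0}|\le2C_1$, the map $Z\mapsto Zq$ from $U$ to $T$ has all its $r$ singular values between $1$ and $O(1)$.

The set $\mathcal V$ meets only $O(1)$ cosets of $u_{Y_0}\Gamma_0$. Indeed, by (F1) and Lemma \ref{critical}(a), each coset that it meets has $\gg bH^r$ points in a fixed $[\cdot]_H$-ball of bounded radius. The whole of $u_{Y_0}\Gamma$ has $\ll bH^r$ points in that ball.

For $v=(p,q)\in\mathcal V$ put
$$E(v)=\{Y\in U:|p_T+(Y-Y_0)q|\le1\}.$$
This set lies between two neighborhoods, each of width $\asymp1$, of an affine subspace of codimension $r$ which passes within $O(H)$ of $Y_0$. Let $\mathcal C\subset U$ be a cube centered at $Y_0$ whose side is $H$ times a large fixed power of two. Then $\mathcal C\subseteq2B$ for large $K$, and $\vol(E(v)\cap\mathcal C)\gg H^{-r}\vol(\mathcal C)$. Therefore
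\begin{equation}\label{lower}
\sum_{v\in\mathcal V}\vol(E(v)\cap\mathcal C)\gg b\vol(\mathcal C).
\end{equation}

If $Y$ lies in a unit cube that meets $E(v)$, then $u_{Y-Y_0}v$ is a nonzero vector of $u_Y\Lambda$ of length $\ll1$. For large $K$ this forces $Y\notin X$. So $E(v)\cap\mathcal C$ is covered by the maximal closed dyadic subcubes $I$ of $\mathcal C$ which miss $X$ and have side $h_I\ge1$. These cubes have disjoint interiors, and none of them is $\mathcal C$, since $Y_0\in X$.

Fix such a cube $I$, and write $h=h_I=x^{1+\gamma}\le R_1$. Its parent contains a point $Y'\in X$. If $E(v)$ meets $I$, then $[u_{Y'-Y_0}v]_h\ll1$, and so $|u_{Y'-Y_0}v|_x\ll x$ by \eqref{norms}. Because $Y'\in X$, the vectors $u_{Y'-Y_0}v$ are $1$-separated in the norm $|\cdot|_x$. They lie in $O(1)$ affine subspaces of dimension at most $r+k-1$. By \eqref{exponents}, their number is
$$\ll x^{r+k-1}\le h^{r-\eta}.$$
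Each of the corresponding sets has $\vol(E(v)\cap I)\ll h^{-r}\vol(I)$. Also $1+\dist(Y,X)\ll h_I$ on $I$. Thus \eqref{lower} gives
$$b\vol(\mathcal C)\ll\sum_Ih_I^{-\eta}\vol(I)\ll\int_{\mathcal C\setminus X}(1+\dist(Y,X))^{-\eta}\,dY .$$
A maximal disjoint family of such cubes $\mathcal C$ with centers in $G$ has total volume $\gg\vol(G)\gg\vol(B)$. Summing over it proves \eqref{goal}.
\end{proof}

\section{A substitute for ubiquity}\label{replace}

Let $\M$ and $\psi$ be as in Theorem \ref{jarnik}. Let $f:O\to\M$ be a $C^{1,\alpha}$ chart, with $O\subseteq\R^d$ open. For $Q\ge1$ define the open set
$$\Omega_Q=\{y\in O:\|f(y)q\|<\psi(|q|)\text{ for some $q\in\Z^n$ with }|q|>Q\}.$$
Then $f^{-1}(W(\psi))=\bigcap_Q\Omega_Q$. Let $O_a$ be the set of $y$ for which the image of $Df(y)$ contains a spanning subspace with constant $a$. This set is closed in $O$, and $O=\bigcup_{j\ge1}O_{1/j}$ by Proposition \ref{linalg}. For integers $t\ge0$ put
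$$\rho_t=2^{-t}\psi(2^t),\qquad\beta_t=2^{nt}\psi(2^t)^m .$$
Note that $\rho_{t+1}\le\rho_t/2$. Given a nonempty compact set $X\subset O$, write $\delta(y)=\dist(y,X)$ and
$$\varphi_t(y)=\begin{cases}(\rho_t/\delta(y))^\theta&\text{if }\rho_t<\delta(y)\le1,\\0&\text{otherwise.}\end{cases}$$

\begin{lemma}\label{onescale}
Let $X\subseteq O\setminus\Omega_Q$ be compact and nonempty, and let $a>0$. For all large $t$ with $\beta_t\ge2^{-\alpha\theta t/3}$,
$$\beta_t\vol\{y:\dist(y,X\cap O_a)\le\rho_t\}\ll\int_{\R^d}\varphi_t .$$
The implied constant depends only on $m,n,\gamma,a$ and on bounds for the singular values of $Df$ near $X$.
\end{lemma}

\begin{proof}
We first show that for large $P$ and all $Y\in f(X)$,
\begin{equation}\label{nosol}
\text{no nonzero $(p,q)\in\Z^N$ satisfies }|q|\le P\text{ and }|p+Yq|<\psi(P).
\end{equation}
Note that $\psi(P)\to0$, which rules out $q=0$. A solution with $|q|>Q$ is excluded because $X$ misses $\Omega_Q$. If $0<|q|\le Q$, some multiple $q'$ of $q$ has $Q<|q'|\le2Q$ and $\|Yq'\|<2Q\psi(P)\le\psi(2Q)$. This is excluded for the same reason.

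Let $A\ge1$ be a constant, let $K$ be given by Proposition \ref{core}, and put
$$\Phi(p,q)=\Bigl(\frac{2Kp}{\psi(2^t)},\frac{2AKq}{2^t}\Bigr),\qquad\beta=\frac1{\det\Phi}\asymp\beta_t,\qquad R=K\beta^{-\lambda}\ll2^{\alpha t/3}.$$
Then $u_Z\Phi=\Phi u_{A\rho_tZ}$. We claim that if $Y'$ is within $A\rho_t$ of a point $Y\in f(X)$, then
\begin{equation}\label{sep}
|\Phi u_{Y'}v|_x\ge K\qquad(v\in\Z^N\setminus\{0\},\ 1\le x\le\max(1,R)).
\end{equation}
Otherwise $v=(p,q)$ has $|q|<2^t/(2Ax)$ and $|p+Y'q|<x^\gamma\psi(2^t)/2$. By regularity,
$$|p+Yq|<x^\gamma\psi(2^t)\le\psi(2^t/x).$$
This contradicts \eqref{nosol} with $P=2^t/x$, which is large. We may assume $K\ge2N$, and then \eqref{sep} with $x=1$ and Minkowski's theorem give $\beta\le1$.

Let $X_t=\{\delta\le\rho_t\}$. Fix $y_1\in X\cap O_a$ and a spanning subspace $U$, with constant $a$, in the image of $Df(y_1)$. Let $\ell$ be the affine map tangent to $f$ at $y_1$. For $|y-y_1|\ll R\rho_t$ we have
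$$|f(y)-\ell(y)|\ll(R\rho_t)^{1+\alpha}=o(\rho_t),$$
since $\rho_t\ll2^{-t}$. Take $A$ to be $1$ plus a local Lipschitz constant of $f$ near $X$. Then \eqref{sep} applies to $Y'=\ell(y)$ for every such $y$ that lies in $X_t$.

Let $y_2\in X_t\cap B(y_1,2R\rho_t)$. Parametrize the fiber through $y_2$ in the direction $Df(y_1)^{-1}U$ by
$$y(Z)=y_2+A\rho_tDf(y_1)^{-1}Z\qquad(Z\in U).$$
For $\Lambda=\Phi u_{\ell(y_2)}\Z^N$ we have $u_Z\Lambda=\Phi u_{\ell(y(Z))}\Z^N$. So Proposition \ref{core} applies to $\Lambda$, to the ball $B=B(0,R)$, and to the set $X^*=\{Z:|Z|\le2R,\ y(Z)\in X_t\}$, which contains $0$. For $Z\in2B\setminus X^*$ and large $t$ we have $\delta(y(Z))\le1$ and
$$\rho_t<\delta(y(Z))\ll\rho_t(1+\dist(Z,X^*)).$$
It follows that $\int_{2B}\varphi_t(y(Z))\,dZ\gg\beta_t\vol(B)$. This holds on every fiber that meets $X_t\cap B(y_1,2R\rho_t)$. By Fubini's theorem, there is a constant $C$ such that
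$$\int_{B(y_1,CR\rho_t)}\varphi_t\gg\beta_t\vol(X_t\cap B(y_1,2R\rho_t)).$$
To finish, sum over $y_1$ in a maximal $R\rho_t$-separated subset of $X\cap O_a$.
\end{proof}

Put $\sigma_0=\alpha\theta/(12N)$. For $0\le\sigma\le\sigma_0$, summing a geometric series gives
\begin{equation}\label{geom}
\sum_t\rho_t^{-\sigma}\varphi_t(y)\ll\delta(y)^{-\sigma}\qquad(\delta(y)>0),
\end{equation}
with a constant depending only on $\theta$. This takes the place of quasi-independence between different scales.

\begin{proposition}\label{null}
Let $0\le\sigma\le\sigma_0$, and suppose that $\sum_qq^{n-1+\sigma}\psi(q)^{m-\sigma}$ diverges. If a nonempty compact set $X\subseteq O\setminus\Omega_Q$ satisfies $\int_{0<\delta\le1}\delta^{-\sigma}<\infty$, then $\vol(X)=0$.
\end{proposition}

\begin{proof}
Since $\psi$ is nonincreasing, $\sum_t\beta_t\rho_t^{-\sigma}=\infty$. We have $\rho_t^m=2^{-Nt}\beta_t$. So a term with $\beta_t<2^{-\alpha\theta t/3}$ satisfies
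$$\beta_t\rho_t^{-\sigma}=\beta_t^{1-\sigma/m}2^{N\sigma t/m}\le2^{-\alpha\theta t/12},$$
and these terms have a finite sum. If $\vol(X)>0$, then $\vol(X\cap O_a)>0$ for some $a$. By Lemma \ref{onescale} and \eqref{geom}, the remaining terms with $t$ large then have sum $\ll\int_{0<\delta\le1}\delta^{-\sigma}<\infty$. This is a contradiction.
\end{proof}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{null} with $\sigma=0$, every compact subset of $O\setminus\Omega_Q$ is null. So $\bigcap_Q\Omega_Q$ has full measure in $O$. Countably many charts cover $\M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jarnik}]
Put $\sigma=d-s$, and write $l(J)$ for the side of a cube $J$. We first show that for every closed cube $J\subset O$ and every $Q$, the Hausdorff content satisfies
\begin{equation}\label{content}
\mathcal H^s_\infty(\Omega_Q\cap J)\gg l(J)^s,
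\end{equation}
with a constant depending only on $d$. Cover $\Omega_Q\cap J$ by open balls $B_i$ of radii $r_i$ with $\sum r_i^s<\infty$, and let $X=J\setminus\bigcup B_i$. Suppose that $X$ is nonempty. On $B_i$ we have $\delta\ge\dist(\cdot,\partial B_i)$. Since $\sigma<1$, this gives $\int_{B_i}\delta^{-\sigma}\ll r_i^s$. Outside $J$ we have $\delta\ge\dist(\cdot,J)$. So the integral in Proposition \ref{null} is finite, and $X$ is null. In either case $\sum r_i^s\ge(\sum r_i^d)^{s/d}\gg l(J)^s$, which proves \eqref{content}.

The rest is the usual construction for sets with large intersection \cite{Fa}. Apply \eqref{content} and Frostman's lemma \cite[Theorem 8.8]{Ma} to the concentric half of $J$, and average the resulting measure over very small translations. We obtain a probability measure $\nu_{J,Q}$ with bounded density and compact support in $\Omega_Q\cap\operatorname{int}J$, such that
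$$\nu_{J,Q}(I)\ll(l(I)/l(J))^s\quad\text{for all cubes }I.$$

Fix $\varepsilon>0$ and a probability measure $\mu_0$ with bounded density and compact support in $O$. Define inductively
$$\mu_j=\sum_J\mu_{j-1}(J)\,\nu_{J,j},$$
where $J$ runs over the dyadic cubes of a small side $l_j$ that have positive $\mu_{j-1}$-measure. Let $I$ be a dyadic cube. If $l(I)\ge l_j$, then $\mu_j(I)=\mu_{j-1}(I)$. If $l(I)\le l_j$, then $\mu_j(I)\le C_{j}\,l_j^{d-s}\,l(I)^s$, where $C_j$ depends on the density of $\mu_{j-1}$ but not on $l_j$.

Let the $l_j$ decrease so fast that $C_jl_j^{d-s}\le\varepsilon$, and that for each $j$ the supports of $\mu_j,\mu_{j+1},\dots$ stay in one compact subset of $\Omega_j$. Then $\mu_j(I)\le\varepsilon\,l(I)^s$ for all $j\ge1$ and all dyadic $I$ with $l(I)\le l_1$. A weak limit of the $\mu_j$ is a probability measure on $\bigcap_j\Omega_j$ which gives mass $\ll\varepsilon\rho^s$ to every ball of small radius $\rho$. By the mass distribution principle, $\mathcal H^s(\bigcap_j\Omega_j)\gg1/\varepsilon$. Since $\varepsilon$ is arbitrary and the chart may be taken bi-Lipschitz, the theorem follows.
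\end{proof}

\begin{proof}[Proof of Theorem \ref{drop}]
Take $\psi(q)=cq^{-n/m}$ and $\gamma=n/m$, so that $\beta_t=c^m$ and $\rho_t=c\,2^{-Nt/m}$. Let $f:\R^d\to\mathcal L$ be an affine isometry. Then $O_a=\R^d$ for some $a$ depending only on the direction of $\mathcal L$. Let $X$ be a nonempty compact subset of the closed set $f^{-1}(\Bad(c))$. By Lemma \ref{onescale} there is $t_0$ such that
$$c^m\vol\{\delta\le\rho_t\}\ll\int\varphi_t\qquad(t\ge t_0),$$
with a constant depending only on $m,n,a$.

Let $0<\sigma\le\sigma_0$ and put $I_j=\int_{\delta\le1}\max(\delta,\rho_j)^{-\sigma}<\infty$. Multiply the last inequality by $\rho_t^{-\sigma}$ and sum over $t_0\le t\le j$. These $\varphi_t$ vanish where $\delta\le\rho_j$, so the right side becomes $\ll I_j$ by \eqref{geom}. On the left we use
$$\sum_{\substack{t_0\le t\le j\\ \rho_t\ge\delta(y)}}\rho_t^{-\sigma}\ge\frac{\max(\delta(y),\rho_j)^{-\sigma}-\rho_{t_0}^{-\sigma}}{2^{N\sigma/m}-1}.$$
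We obtain
$$c^m(I_j-C')\le C\sigma I_j,$$
where $C$ depends only on $m,n,a$, and $C'$ is independent of $j$. Take $\sigma=\kappa c^m$ with $\kappa=\min(\sigma_0,1/(2C))$. Then $I_j\le2C'$, and hence $\vol\{\delta\le\rho_j\}\le2C'\rho_j^\sigma$ for all $j\ge t_0$. So $X$ has upper box dimension at most $d-\kappa c^m$. Countably many such sets cover $f^{-1}(\Bad(c))$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ABRS} M. Aka, E. Breuillard, L. Rosenzweig, N. de Saxc\'e, \emph{Diophantine approximation on matrices and Lie groups}, Geom. Funct. Anal. 28 (2018).
\bibitem{Al} D. Alvey, \emph{A Khintchine type theorem for affine subspaces}, arXiv:2002.06221.
\bibitem{At} M. D. Atkinson, \emph{Primitive spaces of matrices of bounded rank II}, J. Austral. Math. Soc. Ser. A 34 (1983).
\bibitem{Be} V. Beresnevich, \emph{Rational points near manifolds and metric Diophantine approximation}, Ann. of Math. 175 (2012).
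\bibitem{BBKM} V. Beresnevich, V. Bernik, D. Kleinbock, G. Margulis, \emph{Metric Diophantine approximation: the Khintchine--Groshev theorem for non-degenerate manifolds}, Mosc. Math. J. 2 (2002).
\bibitem{BD} V. Beresnevich, S. Datta, \emph{Rational points near manifolds and Khintchine theorem}, arXiv:2505.01227.
\bibitem{BDY} V. Beresnevich, S. Datta, L. Yang, \emph{Weighted Diophantine approximation on manifolds}, arXiv:2602.11045.
\bibitem{BDV06} V. Beresnevich, D. Dickinson, S. Velani, \emph{Measure theoretic laws for lim sup sets}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{BDV07} V. Beresnevich, D. Dickinson, S. Velani, \emph{Diophantine approximation on planar curves and the distribution of rational points}, Ann. of Math. 166 (2007).
\bibitem{BGGV} V. Beresnevich, A. Ganguly, A. Ghosh, S. Velani, \emph{Inhomogeneous dual Diophantine approximation on affine subspaces}, Int. Math. Res. Not. (2020).
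\bibitem{BKM} V. Beresnevich, D. Kleinbock, G. Margulis, \emph{Non-planarity and metric Diophantine approximation for systems of linear forms}, J. Th\'eor. Nombres Bordeaux 27 (2015).
\bibitem{BLVV} V. Beresnevich, L. Lee, R. C. Vaughan, S. Velani, \emph{Diophantine approximation on manifolds and lower bounds for Hausdorff dimension}, Mathematika 63 (2017).
\bibitem{BY} V. Beresnevich, L. Yang, \emph{Khintchine's theorem and Diophantine approximation on manifolds}, Acta Math. 231 (2023).
\bibitem{BoD} J. Bovey, M. Dodson, \emph{The Hausdorff dimension of systems of linear forms}, Acta Arith. 45 (1986).
\bibitem{BS} E. Breuillard, N. de Saxc\'e, \emph{A subspace theorem for manifolds}, J. Eur. Math. Soc. 26 (2024).
\bibitem{Ca} J. W. S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.
\bibitem{Fa} K. Falconer, \emph{Sets with large intersection properties}, J. London Math. Soc. 49 (1994).
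\bibitem{Fl} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. 37 (1962).
\bibitem{Gr} A. Groshev, \emph{A theorem on a system of linear forms}, Dokl. Akad. Nauk SSSR 19 (1938).
\bibitem{Hu} J.-J. Huang, \emph{Extremal affine subspaces and Khintchine--Jarn\'ik type theorems}, Geom. Funct. Anal. 34 (2024).
\bibitem{HL} J.-J. Huang, J. Liu, \emph{Simultaneous approximation on affine subspaces}, arXiv:1811.06531.
\bibitem{Kh} A. Khintchine, \emph{Zur metrischen Theorie der diophantischen Approximationen}, Math. Z. 24 (1926).
\bibitem{Kl} D. Kleinbock, \emph{An extension of quantitative nondivergence and applications to Diophantine exponents}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{KM} D. Kleinbock, G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).
\bibitem{KMW} D. Kleinbock, G. Margulis, J. Wang, \emph{Metric Diophantine approximation for systems of linear forms via dynamics}, Int. J. Number Theory 6 (2010).
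\bibitem{Ma} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem{RSS} F. Ram\'irez, D. Simmons, F. S\"uess, \emph{Rational approximation of affine coordinate subspaces of Euclidean space}, Acta Arith. 177 (2017).
\bibitem{Sc} W. M. Schmidt, \emph{Badly approximable systems of linear forms}, J. Number Theory 1 (1969).
\bibitem{SP} C. de Seguins Pazzis, \emph{From primitive spaces of bounded rank matrices to a generalized Gerstenhaber theorem}, arXiv:1211.5118.
\bibitem{SY} N. Shah, L. Yang, \emph{Equidistribution of curves in homogeneous spaces and Dirichlet's approximation theorem for matrices}, arXiv:1606.00152.
\bibitem{Si} D. Simmons, \emph{A Hausdorff measure version of the Jarn\'ik--Schmidt theorem}, Math. Proc. Cambridge Philos. Soc. 164 (2018).
\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
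\bibitem{Ya} P. Yang, \emph{Equidistribution of expanding translates of curves and Diophantine approximation on matrices}, arXiv:1809.08515.
\end{thebibliography}

\end{document}
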